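\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{mconjecture}{Conjecture}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}

\def\cyc{\mathrm{cyc}}
\def\GL{\mathbf{GL}}
\def\A{\mathbf{A}}
\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\N{\mathrm{N}}
\def\cO{\mathcal{O}}
\def\sR{\mathscr{R}}
\def\sE{\mathscr{E}}
\def\fa{\mathfrak{a}}
\def\fd{\mathfrak{d}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
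\def\fP{\mathfrak{P}}

\begin{document}
\baselineskip 15.8pt

\title{A Short Proof of the Gross--Stark Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gross--Stark conjecture, proved by Dasgupta, Kakde, and Ventullo, expresses the expected leading term at $s=0$ of a Deligne--Ribet $p$-adic $L$-function in terms of a regulator of $p$-units. We give a shorter proof, for every totally real field, every totally odd character, and every prime $p$. We construct one Hecke operator that maps all modular forms in a sequence of classical weights to multiples of an Eisenstein series, and we compare constant terms. The proof uses no Hida families, constructs no cusp form, and needs no prior bound on the order of vanishing.
\end{abstract}

\tableofcontents

\section{Introduction}

Gross's $p$-adic version of Stark's conjecture \cite{gross} describes the trivial zeros of $p$-adic $L$-functions at $s=0$. Its setting is a totally real field $F$, a prime $p$, and a totally odd character of finite order
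\[ \chi \colon G_F \longrightarrow \overline{\Q}^*. \]
We write $\fn$ for the conductor of $\chi$ and $H$ for the CM field that it cuts out, and we regard $\overline{\Q}$ as a subfield of both $\C$ and $\overline{\Q}_p$. Let $\omega$ be the Teichm\"uller character (of conductor $4$ if $p=2$). The $p$-adic $L$-function $L_p(\chi\omega,s)$ of Deligne--Ribet \cite{dr} and Cassou-Nogu\`es \cite{cn} is analytic at $s=0$. For positive integers $k$ with $\omega^{k-1}=1$ it satisfies
\begin{equation} \label{e:interp}
L_p(\chi\omega,1-k) = L(\chi,1-k)\prod_{\fp\mid p}\bigl(1-\chi(\fp)\N\fp^{k-1}\bigr).
\end{equation}
Let $S$ be the set of primes of $F$ above $p$, and put
\[ R=\{\fp\in S:\chi(\fp)=1\}=\{\fp_1,\dotsc,\fp_r\}, \qquad R'=S\setminus R. \]
At $k=1$, exactly $r$ of the factors in (\ref{e:interp}) are zero.

\begin{mconjecture}[Gross] \label{c:order}
The function $L_p(\chi\omega,s)$ vanishes to order exactly $r$ at $s=0$.
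\end{mconjecture}

Gross also predicted the coefficient of $s^r$. Let $E$ be a finite extension of $\Q_p$ containing the values of all narrow ray class characters of $F$ modulo $\fn p$, and let
\[ U_\chi=\{u\in\cO_H[1/p]^*\otimes E : \sigma u=\chi^{-1}(\sigma)u \text{ for all } \sigma\in\Gal(H/F)\}. \]
Choose a prime $\fP_i$ of $H$ above each $\fp_i$. Since $H_{\fP_i}=F_{\fp_i}$, the homomorphisms
\[ o_i=\ord_{\fp_i}, \qquad \ell_i=\log_p\circ\Norm_{F_{\fp_i}/\Q_p} \qquad (\log_p p=0) \]
on $F_{\fp_i}^*$ define linear forms on $U_\chi$. By the unit theorem and the finiteness of the class number, $(o_1,\dotsc,o_r)\colon U_\chi\to E^r$ is an isomorphism. We fix a basis $u_1,\dotsc,u_r$ of $U_\chi$. With the normalization of \cite[\S1.1]{dkv}, Gross's regulator is
\[ \sR_p(\chi)=\frac{\det(-\ell_i(u_j))}{\det(o_i(u_j))}. \]

\begin{mconjecture}[Gross] \label{c:gross}
We have
\[ \frac{L_p^{(r)}(\chi\omega,0)}{r!\,L(\chi,0)}=\sR_p(\chi)\prod_{\fp\in R'}(1-\chi(\fp)). \]
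\end{mconjecture}

This is the Gross--Stark conjecture. Gross proved it for $F=\Q$. For $r=1$ it was proved by Dasgupta, Darmon, and Pollack \cite{ddp} under two hypotheses, which Ventullo \cite{v} removed. The general case is the main theorem of Dasgupta, Kakde, and Ventullo \cite{dkv}. Their proof takes as an input the inequality
\begin{equation} \label{e:ineq}
\ord_{s=0}L_p(\chi\omega,s)\ge r,
\end{equation}
which comes from the Main Conjecture \cite{wiles} for odd $p$, and from the work of Charollois--Dasgupta \cite{cd} or Spiess \cite{spiess} for all $p$. The purpose of this paper is to give a simpler proof of Conjecture~\ref{c:gross}, which yields (\ref{e:ineq}) at the same time.

\begin{ithm} \label{t:main}
For all $F$, $\chi$, and $p$, we have
\[ L_p(\chi\omega,s)=\sR_p(\chi)\,L(\chi,0)\prod_{\fp\in R'}(1-\chi(\fp))\cdot s^r+O(s^{r+1}). \]
\end{ithm}

As in \cite{dkv}, it follows that Conjecture~\ref{c:order} is equivalent to $\sR_p(\chi)\neq0$. We do not address that question. For $r=0$, Theorem~\ref{t:main} is the case $k=1$ of (\ref{e:interp}), so we assume from now on that $r\ge1$. The rest of the introduction outlines the argument and its relation to earlier work.

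\subsection{A Determinant in the Hecke Algebra}

We choose odd weights $k_n\ge3$ that tend $p$-adically to $1$, and let $M_n$ be the space of all Hilbert modular forms of weight $k_n$, level $\fn p$, and character $\chi$. It contains an ordinary Eisenstein series $\sE_n$ with constant term $2^{-[F:\Q]}L_p(\chi\omega,1-k_n)$, and the $\sE_n$ converge to a weight one eigenform $\sE_\infty$. The generalized eigenspace of $\sE_\infty$ contains a second Eisenstein series $f_\infty$, whose constant term (averaged over the narrow class group) is
\[ 2^{-[F:\Q]}L(\chi,0)\prod_{\fp\in R'}(1-\chi(\fp)). \]
A compact Hecke algebra $\T$ acts on all these forms at once. Let $\nu_n(t)$ be the eigenvalue of $t\in\T[1/p]$ on $\sE_n$. The precise definitions are in \S\ref{s:hecke}.

\begin{ithm} \label{t:op}
There is an operator $D\in\T[1/p]$ such that:
\begin{enumerate}
\item $D$ maps $M_n$ into the line spanned by $\sE_n$, for every $n\ge1$;
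\item $Df_\infty=\det(o_i(u_j))\cdot\sE_\infty$;
\item $\nu_n(D)/(k_n-1)^r\to\det(\ell_i(u_j))$ as $n\to\infty$.
\end{enumerate}
\end{ithm}

Thus the denominator and the numerator of the regulator arise from the same operator. To deduce Theorem~\ref{t:main}, we approximate $f_\infty$ by forms $f_n\in M_n$. By (1) and (2), $Df_n=\gamma_n\sE_n$ with $\gamma_n\to\det(o_i(u_j))$. On the other hand, $D$ multiplies averaged constant terms by $\nu_n(D)$. Equating constant terms and using (3) gives Gross's formula.

Up to a factor that fixes $\sE_\infty$, the operator $D$ is the determinant of an $r\times r$ matrix of Hecke operators. On a cuspidal eigenform this matrix is singular, because of a linear relation that comes from applying Artin reciprocity to the $u_j$.

\subsection{Comparison with Earlier Proofs}

The proof is an instance of Ribet's method \cite{ribet}, \cite{wiles}, and the closest earlier work is \cite{dkv}. From that paper we take the orthogonality between cocycles and $p$-units, the generation of the module of upper right matrix entries by inertia, the passage from $r$ linear relations to a vanishing determinant, and the use of $\prod_{\fp\in R}(U_\fp-1)$ in weight one. The form $f_\infty$ and the removal of unrelated Eisenstein series by Hecke operators go back to \cite{ddp}. We prove what we need of all this.

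Working in classical weights with powers of a lifted Hasse invariant is a standard device. It is used, for example, by Dasgupta and Kakde \cite{dk}, whose integral results require a much more elaborate form of Ribet's method. Emerton \cite{em} studied the Eisenstein ideal through a Hecke operator that represents the constant term. Betina, Dimitrov, and Pozzi \cite{bdp} (for $F=\Q$) and Betina, Dimitrov, and Shih \cite{bds} (for $r=1$ and odd $p$) proved Gross's formula from the geometry of the eigenvariety at $\sE_\infty$, and such an operator appears in \cite{bds}. One can think of $D$ as a multiple of that operator, constructed from Galois representations.

What is new here is that the determinant of \cite{dkv}, which is a relation in the cuspidal Hecke algebra, is applied as an operator to forms that are not cuspidal. This removes the following parts of the earlier proof.
\begin{itemize}
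\item In \cite[\S3]{dkv} one constructs a cuspidal Hida family and determines the Artinian ring through which the Hecke algebra acts on a truncation of it. There are three cases, depending on $R'$ and on the orders of vanishing for $\chi$ and $\chi^{-1}$, and the third needs a second cocycle. None of this occurs here, and $L_p(\chi^{-1}\omega,s)$ plays no role.
\item We need only that $f_n\to f_\infty$, at any rate of convergence. Hence $\Lambda$-adic forms and representations are not used, and neither is Ventullo's family through the constant form $1$.
\item The inequality (\ref{e:ineq}) is a conclusion and not an input.
\end{itemize}
A separate simplification concerns \cite[\S4.1]{dkv}, where a basis is put in general position with respect to the ordinary lines. We just diagonalize a complex conjugation, as one does in rank one \cite{v}. If an ordinary line is in bad position, then a row of our matrix is zero, and the determinant vanishes all the same.

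Besides class field theory and (\ref{e:interp}), we use the basic theory of Hilbert modular forms recalled in \S\ref{s:notation}, a lift of the Hasse invariant (Theorem~\ref{t:hasse}), and the Galois representations of classical ordinary newforms (Theorem~\ref{t:wiles}).

\section{Reciprocity for Cocycles and Units} \label{s:rec}

Fix a complex conjugation $\tau\in G_F$, so that $\chi(\tau)=-1$. For $\fp\in S$, fix decomposition and inertia groups $G_\fp\supset I_\fp$, compatibly with $\fP_i$ when $\fp=\fp_i$. We write $\Frob$ for arithmetic Frobenius elements and $\epsilon_{\cyc}$ for the $p$-adic cyclotomic character. Reciprocity maps send uniformizers to inverses of Frobenius elements. Thus if $\sigma\in G_{\fp_i}$ lifts $\rec(x)$, with $x\in F_{\fp_i}^*$, then
\begin{equation} \label{e:rec}
\sigma\equiv\Frob_{\fp_i}^{-o_i(x)} \pmod{I_{\fp_i}}, \qquad \log_p\epsilon_{\cyc}(\sigma)=\ell_i(x).
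\end{equation}
Write each $u_j$ as an $E$-linear combination of $p$-units $x$. Replacing each $x$ by a lift of $\rec(x)$ to $G_{\fp_i}$ gives an element
\[ \sigma_{ij}\in E[G_{\fp_i}]. \]
Functions on a group will always be extended linearly to its group ring. The next proposition is a version of the results of \cite[\S2]{dkv}.

\begin{prop} \label{p:rec}
Let $W$ be a finite dimensional $E$-vector space, and let $\beta\colon G_F\to W$ be a continuous function with
\begin{equation} \label{e:cocycle}
\beta(\sigma\sigma')=\beta(\sigma')+\chi(\sigma')\beta(\sigma).
\end{equation}
Suppose that $\beta(\tau)=0$ and that $\beta(G_\fp\cap G_H)=0$ for all $\fp\in R'$. Then:
\begin{enumerate}
\item every value of $\beta$ lies in the span of $\beta(I_{\fp_1}),\dotsc,\beta(I_{\fp_r})$;
\item $\sum_{i=1}^r\beta(\sigma_{ij})=0$ for $j=1,\dotsc,r$.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{e:cocycle}), $\beta$ is a homomorphism on $G_H$, and $\beta(\sigma h\sigma^{-1})=\chi^{-1}(\sigma)\beta(h)$ for $h\in G_H$ and $\sigma\in G_F$. Composition with the Artin map gives a continuous homomorphism
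\[ \Phi\colon\A_H^*/H^*\longrightarrow W, \qquad \Phi(\sigma x)=\chi^{-1}(\sigma)\Phi(x). \]
Let $\Phi_w$ be its restriction to $H_w^*$. If $w$ is archimedean, then $\Phi_w=0$ by connectedness. If $w$ lies above $R'$, then $\Phi_w=0$ by hypothesis and conjugation. If $w$ is finite and prime to $p$, then $\Phi_w$ kills the local units, since compact subgroups of $W$ are torsion-free and pro-$p$.

As the class group of $H$ is finite, the span of $\beta(G_H)$ is therefore generated by the images of the local units above $R$. By conjugation it is generated by the $\beta(I_{\fp_i})$. Given $\sigma\in G_F$, write $\tau\sigma=\sigma\tau h$ with $h\in G_H$. Applying (\ref{e:cocycle}) to both sides gives $\beta(\sigma)=\beta(h)-\beta(\sigma)$, so $\beta(\sigma)=\beta(h)/2$. This proves (1).

Since $\Phi$ kills principal id\`eles, the sum of the $\Phi_w$ over the places $w$ above $R$ vanishes on $\cO_H[1/p]^*$, and so by linearity on $U_\chi$. For $\sigma\in\Gal(H/F)$ we have
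\[ \Phi_{\sigma\fP_i}(u_j)=\chi^{-1}(\sigma)\Phi_{\fP_i}(\sigma^{-1}u_j)=\Phi_{\fP_i}(u_j)=\beta(\sigma_{ij}). \]
Summing over $i$ and $\sigma$ gives $[H:F]\sum_i\beta(\sigma_{ij})=0$.
\end{proof}

\section{The Hecke Algebra Near Weight One} \label{s:hecke}

\subsection{Notation on Hilbert Modular Forms} \label{s:notation}

For the facts in this subsection see \cite[\S\S1--2]{shim} and \cite[\S2, \S4]{dkconst}, and \cite{miyake} for newforms.

Let $M_k(\fn p,\chi)$ be the space of Hilbert modular forms of odd parallel weight $k\ge1$, level $\fn p$, and character $\chi$. A form $f$ has one normalized $q$-expansion for each $\lambda\in\Cl^+(F)$, and products of forms correspond to products of $q$-expansions. The constant terms are written $c_\lambda(0,f)$. The other coefficients are written $c(\fa,f)$, with $\fa$ a nonzero ideal of $\cO_F$, and they determine $f$. The space has a basis of forms with coefficients in the ring of integers of a number field, and we extend scalars to $\overline{\Q}_p$. Put
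\[ c_0(f)=\frac1{\#\Cl^+(F)}\sum_\lambda c_\lambda(0,f). \]
The commuting Hecke operators $T_\fl$ ($\fl\nmid\fn p$) and $U_\fp$ ($\fp\in S$), and the operators $f\mapsto f|\fd$ that multiply the level by $\fd$, satisfy
\begin{equation} \label{e:hecke}
\begin{gathered}
c(\fa,T_\fl f)=c(\fa\fl,f)+\chi(\fl)\N\fl^{k-1}c(\fa/\fl,f), \qquad c(\fa,U_\fp f)=c(\fa\fp,f),\\
c(\fa,f|\fd)=c(\fa/\fd,f), \qquad c_0(f|\fd)=c_0(f).
\end{gathered}
\end{equation}
Here coefficients at non-integral ideals are zero.

For primitive narrow ray class characters with $\psi_1\psi_2=\chi$, there is an Eisenstein series $E_k(\psi_1,\psi_2)$ of level $\cond(\psi_1)\cond(\psi_2)$ with
\[ c(\fa,E_k(\psi_1,\psi_2))=\sum_{\fd\mid\fa}\psi_1(\fa/\fd)\psi_2(\fd)\N\fd^{k-1}. \]
Averaging the usual formulas for its constant terms gives
\begin{equation} \label{e:const}
\begin{aligned}
c_0(E_k(1,\chi))&=2^{-[F:\Q]}L(\chi,1-k) && \text{for } k\ge1,\\
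c_0(E_k(\psi_1,\psi_2))&=0 && \text{for } k\ge3,\ \psi_1\neq1.
\end{aligned}
\end{equation}
(When $k=1$ and $\fn=1$, the constant term $c_\lambda(0,E_1(1,\chi))$ has a second summand proportional to $\chi^{-1}(\lambda)$, whose average is zero.) For $J\subset S$, let $E_k(1,\chi_J)\in M_k(\fn p,\chi)$ be obtained from $E_k(1,\chi)$ by applying $f\mapsto f-\chi(\fp)\N\fp^{k-1}f|\fp$ for each $\fp\in J$. Then
\begin{equation} \label{e:eisj}
\begin{aligned}
c(\fa,E_k(1,\chi_J))&=\sum_{\fd\mid\fa,\ (\fd,J)=1}\chi(\fd)\N\fd^{k-1},\\
c_0(E_k(1,\chi_J))&=2^{-[F:\Q]}L(\chi,1-k)\prod_{\fp\in J}(1-\chi(\fp)\N\fp^{k-1}).
\end{aligned}
\end{equation}

Now let $k\ge3$. By a \emph{primitive form} we mean a normalized cuspidal newform or a series $E_k(\psi_1,\psi_2)$ as above, with character $\chi$ and level dividing $\fn p$. For a primitive form $g$ of level $\fn_g$, let $M[g]$ be the span of the $g|\fd$ with $\fd\fn_g\mid\fn p$. Then
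\begin{equation} \label{e:decomp}
M_k(\fn p,\chi)=\bigoplus_g M[g],
\end{equation}
and $T_\fl$ acts on $M[g]$ as the scalar $c(\fl,g)$. For $\fp\in S$, let $\alpha_\fp,\alpha_\fp'$ be the reciprocal roots of the Euler factor of $g$ at $\fp$. Their sum is $c(\fp,g)$. Their product is $\chi(\fp)\N\fp^{k-1}$ if $\fp\nmid\fn_g$ and is $0$ otherwise, so we may label them so that $\alpha'_\fp$ is not a $p$-adic unit. From (\ref{e:hecke}) we get
\begin{equation} \label{e:old}
U_\fp(g|\fd)=\begin{cases} g|\fd\fp^{-1} & \text{if } \fp\mid\fd,\\
(\alpha_\fp+\alpha'_\fp)\,g|\fd-\alpha_\fp\alpha'_\fp\,g|\fd\fp & \text{if } \fp\nmid\fd.\end{cases}
\end{equation}
In particular, $U_\fp^m(U_\fp-\alpha_\fp)(U_\fp-\alpha'_\fp)$ kills $M[g]$ for large $m$.

\subsection{Approximation of Weight One Forms}

We use the fact that a power of the Hasse invariant lifts to characteristic zero. The following formulation is \cite[Theorem 10.7]{sil}. For earlier versions see \cite[Lemma 1.4.2]{wiles2} and \cite[Lemma 11.10]{ag}.

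\begin{theorem} \label{t:hasse}
For some even $w>0$ divisible by $p-1$, there is a Hilbert modular form $V$ of weight $w$, level $1$, and trivial character whose $q$-expansions have coefficients in $\Z_{(p)}$ and are congruent to $1$ modulo $p$.
\end{theorem}

(A form $V$ of level $p^m$ would serve equally well, with $\fn p$ replaced by $\fn p^m$ throughout.) For $n\ge1$ put $k_n=1+wp^n$, and put $k_\infty=1$. Define
\[ \sE_n=E_{k_n}(1,\chi_S) \quad (n\le\infty), \qquad f_\infty=E_1(1,\chi_{R'}), \qquad f_n=f_\infty V^{p^n} \quad (n<\infty). \]
For finite $n$, the forms $\sE_n$ and $f_n$ lie in $M_n=M_{k_n}(\fn p,\chi)$. By (\ref{e:interp}), (\ref{e:eisj}), and the congruence $V^{p^n}\equiv1\pmod{p^n}$, we have
\begin{equation} \label{e:c0}
\begin{aligned}
c_0(\sE_n)&=2^{-[F:\Q]}L_p(\chi\omega,1-k_n),\\
\lim_{n\to\infty}c_0(f_n)&=2^{-[F:\Q]}L(\chi,0)\prod_{\fp\in R'}(1-\chi(\fp)).
\end{aligned}
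\end{equation}

Let $M_\infty$ be the span of the forms $E_1(1,\chi_J)$ with $R'\subset J\subset S$. On this space $T_\fl=1+\chi(\fl)$. By (\ref{e:eisj}), the operator $U_\fp-1$ sends $E_1(1,\chi_J)$ to $0$ if $\fp\in J$, and to $E_1(1,\chi_{J\cup\{\fp\}})$ if $\fp\notin J$. Hence
\begin{equation} \label{e:jordan}
(U_\fp-1)^2M_\infty=0, \qquad \prod_{i=1}^r(U_{\fp_i}-1)f_\infty=\sE_\infty.
\end{equation}

\subsection{Hecke Action in All Weights}

For $\sigma\in G_F$, let $\epsilon(\sigma)$ be the operator that acts on each $M_n$, $n\le\infty$, as the scalar $\epsilon_{\cyc}(\sigma)^{k_n-1}$. Let
\[ \tilde\T\subset\prod_{n\le\infty}\End(M_n) \]
be the closure, in the product topology, of the $\cO_E$-algebra generated by the $T_\fl$, the $U_\fp$, and the $\epsilon(\sigma)$. In each $M_n$, the generators preserve the lattice of forms whose coefficients $c(\fa,f)$ are integers of a fixed, sufficiently large finite extension of $E$. So $\tilde\T$ is a commutative profinite ring. Each $\sE_n$ is an eigenform with $c(1,\sE_n)=1$, and its eigenvalues define a continuous homomorphism $\nu_n\colon\tilde\T\to\cO_E$. We write $\varphi=\nu_\infty$.

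\begin{lemma} \label{l:limit}
Let $t\in\tilde\T$, and let $n$ run through the positive integers. Then:
\begin{enumerate}
\item $\nu_n(t)\equiv\varphi(t)\pmod{p^n}$;
\item $c(1,tf_n)\to c(1,tf_\infty)$ as $n\to\infty$;
\item $c_0(tf)=\nu_n(t)c_0(f)$ for all $f\in M_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs $(f,f')\in M_n\times M_\infty$ such that $c(\fa,f)$ and $c(\fa,f')$ are integral and congruent modulo $p^n$ for every $\fa$. We have $x^{k_n-1}\equiv1\pmod{p^n}$ for $x\in\Z_p^*$. By (\ref{e:hecke}), this closed module of pairs is therefore stable under the generators of $\tilde\T$, and so under $\tilde\T$. It contains $(\sE_n,\sE_\infty)$. It also contains $(p^mf_n,p^mf_\infty)$, where $p^m$ clears the denominators of the constant terms of $f_\infty$. This gives (1) and (2).

It suffices to check (3) for a generator $t$ and for $f=g|\fd$ with $g$ primitive. By (\ref{e:const}), $c_0$ vanishes on $M[g]$ unless $g=E_{k_n}(1,\chi)$. On that summand, $T_\fl$ and $\epsilon(\sigma)$ are the required scalars. Moreover $\alpha_\fp=1$ there, so (\ref{e:old}) and $c_0(g|\fd)=c_0(g)$ give $c_0\circ U_\fp=c_0$.
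\end{proof}

A commutative profinite ring is a product of profinite local rings. Let $\T=e\tilde\T$ be the local factor through which $\varphi$ factors, where $e$ is the corresponding idempotent. It acts on each $M_n$, killing $(1-e)M_n$. We keep the names $T_\fl$, $U_\fp$, $\epsilon(\sigma)$ for the images of these operators in $\T$. By Lemma~\ref{l:limit}(1) we have $\nu_n(e)=1$, that is, $e\sE_n=\sE_n$.

Let $\Sigma$ be the set of primitive forms $g$, of all the weights $k_n$ with $n<\infty$, for which $eM[g]\neq0$.

\begin{lemma} \label{l:scalar}
Let $g\in\Sigma$. Then $\alpha_\fp$ is a unit for all $\fp\in S$, and $\T$ acts on $eM[g]$ through a continuous homomorphism $\nu_g\colon\T\to\overline{\Q}_p$ with $\nu_g(U_\fp)=\alpha_\fp$. If $g=E_{k_n}(1,\chi)$, then $eM[g]$ is the line spanned by $\sE_n$.
\end{lemma}

\begin{proof}
Since $\varphi(U_\fp)=1$, the element $U_\fp$ is a unit of $\T$, and its eigenvalues on $eM[g]$ are $p$-adic units. Hence $U_\fp^m(U_\fp-\alpha'_\fp)$ is invertible on $eM[g]$, and $U_\fp=\alpha_\fp$ there. The other generators are scalars on all of $M[g]$.

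If $g=E_{k_n}(1,\chi)$, then $\fn_g=\fn$, so the ideals $\fd$ that occur in $M[g]$ are products of primes in $S$. As $U_\fp=1$ on $eM[g]$, the first case of (\ref{e:old}) gives $e(g|\fd)=eg$. So $eM[g]$ is a line, and it contains $\sE_n$.
\end{proof}

We extend $\varphi$, $\nu_n$, and $\nu_g$ to $\T[1/p]$, and we let $\fm$ be the kernel of $\varphi\colon\T[1/p]\to E$.

\section{Construction of a Cocycle} \label{s:cocycle}

\subsection{Representations Associated to Newforms}

We need the following theorem \cite[Theorems 1 and 2]{wiles2}. The irreducibility is due to Ribet; see also \cite[Proposition 3.1]{taylor}.

\begin{theorem}[Wiles] \label{t:wiles}
Let $g$ be a cuspidal newform of parallel weight $k\ge2$ and character $\chi$ such that $\alpha_\fp$ is a unit for all $\fp\in S$. There are a finite extension $K_g$ of $E$ and a continuous irreducible representation $\rho_g\colon G_F\to\GL_2(K_g)$ such that:
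\begin{enumerate}
\item $\rho_g$ is unramified at each prime $\fl\nmid\fn_gp$, and $\tr\rho_g(\Frob_\fl)=c(\fl,g)$;
\item $\det\rho_g=\chi\epsilon_{\cyc}^{k-1}$;
\item for $\fp\in S$, the restriction of $\rho_g$ to $G_\fp$ has an unramified one-dimensional quotient on which $\Frob_\fp$ acts by $\alpha_\fp$.
\end{enumerate}
\end{theorem}

This applies to every cuspidal $g\in\Sigma$. For $g=E_k(\psi_1,\psi_2)$ we put $\rho_g=\psi_1\oplus\psi_2\epsilon_{\cyc}^{k-1}$. For $\sigma\in G_F$, let $T(\sigma)\in\prod_{n\le\infty}\End(eM_n)$ act as $\tr\rho_g(\sigma)$ on $eM[g]$ for $g\in\Sigma$, and as $1+\chi(\sigma)$ on $eM_\infty$. The function $T$ is continuous and $T(\Frob_\fl)=T_\fl$. Since $\T$ is closed, the Chebotarev density theorem shows that $T(\sigma)\in\T$ for all $\sigma$.

For $\fp\in S$, let $\eta_\fp\colon G_\fp\to\T^*$ be the continuous unramified character with $\eta_\fp(\Frob_\fp)=U_\fp$. We define three functions with values in $\T[1/p]$:
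\begin{gather*}
a(\sigma)=\frac{T(\sigma)+T(\tau\sigma)}2, \qquad d(\sigma)=\frac{T(\sigma)-T(\tau\sigma)}2 \qquad (\sigma\in G_F),\\
\delta_\fp(\sigma)=\chi\epsilon\eta_\fp^{-1}(\sigma)-a(\sigma) \qquad (\sigma\in G_\fp).
\end{gather*}
Evaluation on $\sE_\infty$ shows that
\begin{equation} \label{e:modm}
a\equiv1, \qquad d\equiv\chi, \qquad \delta_\fp\equiv\chi-1 \pmod{\fm}.
\end{equation}
For cuspidal $g\in\Sigma$, the involution $\rho_g(\tau)$ has determinant $-1$. We choose a basis in which it is $\mathrm{diag}(1,-1)$. Then
\[ \rho_g(\sigma)=\begin{pmatrix}\nu_g(a(\sigma)) & b_g(\sigma)\\ * & \nu_g(d(\sigma))\end{pmatrix} \]
for a function $b_g\colon G_F\to K_g$. By irreducibility, $b_g$ is not identically zero.

\begin{lemma} \label{l:local}
Let $g\in\Sigma$ be cuspidal and let $\fp\in S$. Then either $\nu_g\circ\delta_\fp=0$ on $G_\fp$, or there is an $x\in K_g$ such that $b_g=x\cdot(\nu_g\circ\delta_\fp)$ on $G_\fp$.
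\end{lemma}

\begin{proof}
By Theorem~\ref{t:wiles}, $G_\fp$ acts on some line through the character $\xi=\nu_g\circ(\chi\epsilon\eta_\fp^{-1})$. If this line is spanned by $\binom10$, then $\nu_g\circ a=\xi$ on $G_\fp$. Otherwise it is spanned by a vector $\binom x1$, and then $x\,\nu_g(a(\sigma))+b_g(\sigma)=x\,\xi(\sigma)$ for $\sigma\in G_\fp$.
\end{proof}

\subsection{The Module of Upper Right Entries}

Let $K=\prod_gK_g$, with the product topology, where $g$ runs over the cuspidal members of $\Sigma$. The $\nu_g$ make $K$ a $\T[1/p]$-algebra. Put
\[ \rho=(\rho_g)\colon G_F\longrightarrow\GL_2(K), \qquad b=(b_g)\colon G_F\longrightarrow K, \]
and let $B\subset K$ be the $\T[1/p]$-module generated by $b(G_F)$. The next lemma is what makes our construction uniform in the weight. Its proof is a classical use of the Cayley--Hamilton identity.

\begin{lemma} \label{l:finite}
The $\T[1/p]$-module $B$ is finitely generated, and the map $\beta\colon G_F\to B/\fm B$ induced by $b$ is continuous.
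\end{lemma}

\begin{proof}
For $\sigma\in G_H$, the elements $T(\sigma)-2$ and $\chi\epsilon(\sigma)-1$ lie in the maximal ideal of $\T$, so they are topologically nilpotent. Hence the characteristic polynomial of each $\rho_g(\sigma)$ reduces to $(X-1)^2$, and $\rho(G_H)$ is a pro-$p$ group. Its Frattini quotient is finite, because $H$ has only finitely many cyclic extensions of degree $p$ unramified outside $\fn p$. So $\rho(G_H)$ is topologically finitely generated, and therefore so is $\rho(G_F)$. Let $X_1,\dotsc,X_m$ be topological generators of $\rho(G_F)$.

Let $A$ be the $\T$-span of the $2^m$ products $X_{i_1}\cdots X_{i_l}$ with $i_1<\dots<i_l$ and $l\ge0$. Traces and determinants of elements of $\rho(G_F)$ lie in the image of $\T$. So the identities
\begin{align*}
X^2&=\tr(X)X-\det(X),\\
XY+YX&=\tr(X)Y+\tr(Y)X+\tr(XY)-\tr(X)\tr(Y)
\end{align*}
for $2\times2$ matrices show, by induction on the length, that $A$ contains every product of the $X_i$. These products are dense in the profinite group $\rho(G_F)$, and $A$ is compact, so $\rho(G_F)\subset A$. Taking upper right entries, we see that the $\T$-span $B_0$ of $b(G_F)$ is finitely generated. Clearly $B=B_0[1/p]$.

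Let $P$ be the kernel of $\varphi\colon\T\to\cO_E$. Both $B_0$ and $PB_0$ are compact, so the quotient topology on the finitely generated $\cO_E$-module $B_0/PB_0$ is Hausdorff, and hence is its $p$-adic topology. As $B/\fm B=(B_0/PB_0)[1/p]$, the map $\beta$ is continuous.
\end{proof}

\subsection{Relations from Reciprocity}

Write $\fm[I_\fp]$ for the set of finite formal sums of elements of $I_\fp$ with coefficients in $\fm$.

\begin{prop} \label{p:relations}
There are elements $y\in1+\fm$ and $\mu_{ij}\in\fm[I_{\fp_i}]$, for $1\le i,j\le r$, with the following properties.
\begin{enumerate}
\item The module $yB$ is contained in the $\T[1/p]$-span $B_I$ of $b(I_{\fp_1}),\dotsc,b(I_{\fp_r})$.
\item The elements $\theta_{ij}=y\sigma_{ij}-\mu_{ij}\in\T[1/p][G_{\fp_i}]$ satisfy $\sum_{i=1}^r b(\theta_{ij})=0$ for each $j$.
\end{enumerate}
\end{prop}

\begin{proof}
We check that $\beta\colon G_F\to B/\fm B$ satisfies the hypotheses of Proposition~\ref{p:rec}. By Lemma~\ref{l:finite} it is continuous, with finite dimensional target. We have $b(\tau)=0$ and
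\[ b(\sigma\sigma')=a(\sigma)b(\sigma')+d(\sigma')b(\sigma), \]
which gives (\ref{e:cocycle}) by (\ref{e:modm}). In either case of Lemma~\ref{l:local}, the identity
\[ \delta_\fp(\sigma')b(\sigma)=\delta_\fp(\sigma)b(\sigma') \qquad (\sigma,\sigma'\in G_\fp) \]
holds in the factor $K_g$, so it holds in $B$. If $\fp\in R'$, we can choose $\sigma'\in G_\fp$ with $\chi(\sigma')\neq1$. Reducing modulo $\fm B$ and using (\ref{e:modm}), we find $\beta(\sigma)=0$ for $\sigma\in G_\fp\cap G_H$.

Proposition~\ref{p:rec}(1) now says that $B=B_I+\fm B$. By Nakayama's lemma, some $y\in1+\fm$ kills the finitely generated module $B/B_I$. Proposition~\ref{p:rec}(2) says that $\sum_ib(\sigma_{ij})\in\fm B$. Hence $y\sum_ib(\sigma_{ij})$ lies in $\fm B_I$, and so it equals $\sum_ib(\mu_{ij})$ for suitable $\mu_{ij}\in\fm[I_{\fp_i}]$.
\end{proof}

\section{Computation of the Leading Term}

\subsection{Proof of Theorem~\ref{t:op}}

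The pairs $(\psi_1,\psi_2)$ that occur in (\ref{e:decomp}) form a finite set that does not depend on $n$. For each such pair other than $(1,\chi)$ and $(\chi,1)$, linear independence of characters gives a $\sigma\in G_F$ with $\psi_1(\sigma)+\psi_2(\sigma)\neq1+\chi(\sigma)$. The operator
\[ \frac{T(\sigma)-\psi_1(\sigma)-\psi_2(\sigma)\epsilon(\sigma)}{1+\chi(\sigma)-\psi_1(\sigma)-\psi_2(\sigma)}\in1+\fm \]
kills $M[E_{k_n}(\psi_1,\psi_2)]$ for every finite $n$. Let $z\in1+\fm$ be the product of these operators. With $y$ and $\theta_{ij}$ as in Proposition~\ref{p:relations}, and with $\delta_i=\delta_{\fp_i}$, we define
\[ \Delta=\det\bigl(\delta_i(\theta_{ij})\bigr)_{1\le i,j\le r}, \qquad D=yz\Delta\in\T[1/p]. \]
Since $\chi$ is trivial on $G_{\fp_i}$, we have $\delta_i=\epsilon\eta_{\fp_i}^{-1}-a$.

\begin{proof}[Proof of (1)]
By (\ref{e:decomp}) and Lemma~\ref{l:scalar}, we must show that $\nu_g(D)=0$ for every $g\in\Sigma$ other than the $E_{k_n}(1,\chi)$. Because of the factor $z$, only the $E_{k_n}(\chi,1)$ and the cusp forms remain.

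Let $g=E_{k_n}(\chi,1)$. On $eM[g]$ we have $T=\chi+\epsilon$. As $\epsilon(\tau)=1$, this gives $a=\epsilon$. We also have $U_{\fp_i}=\chi(\fp_i)=1$ there. So $\nu_g\circ\delta_i=0$ for all $i$, and $\nu_g(\Delta)=0$ because $r\ge1$.

Let $g$ be cuspidal. If $\nu_g\circ\delta_i=0$ for some $i$, then the matrix $\bigl(\nu_g(\delta_i(\theta_{ij}))\bigr)$ has a zero row. Otherwise Lemma~\ref{l:local} gives $x_1,\dotsc,x_r\in K_g$ with $b_g=x_i\cdot(\nu_g\circ\delta_i)$ on $G_{\fp_i}$, and Proposition~\ref{p:relations}(2) becomes
\[ \sum_{i=1}^rx_i\,\nu_g(\delta_i(\theta_{ij}))=0 \qquad (j=1,\dotsc,r). \]
If some $x_i$ is nonzero, then $\nu_g(\Delta)=0$. If all the $x_i$ are zero, then $b_g$ vanishes on every $I_{\fp_i}$. Proposition~\ref{p:relations}(1) then gives $\nu_g(y)b_g=0$ on $G_F$, and so $\nu_g(y)=0$. In each case $\nu_g(D)=0$.
\end{proof}

\begin{proof}[Proof of (2)]
On $eM_\infty$ we have $a=\epsilon=1$, so $\delta_i=\eta_{\fp_i}^{-1}-1$ there. This function vanishes on $I_{\fp_i}$. By (\ref{e:rec}) and (\ref{e:jordan}), its value at a lift of $\rec(x)$ is
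\[ U_{\fp_i}^{o_i(x)}-1=o_i(x)(U_{\fp_i}-1). \]
Hence $\delta_i(\theta_{ij})$ acts on $eM_\infty$ as $y\,o_i(u_j)(U_{\fp_i}-1)$. Using (\ref{e:jordan}) again, and $\varphi(y)=\varphi(z)=1$, we get
\[ Df_\infty=\det(o_i(u_j))\cdot y^{r+1}z\prod_{i=1}^r(U_{\fp_i}-1)f_\infty=\det(o_i(u_j))\cdot\sE_\infty. \qedhere \]
\end{proof}

\begin{proof}[Proof of (3)]
On $\sE_n$ we have $T=1+\chi\epsilon$, so $a=1$, and we have $U_{\fp_i}=1$. Thus for $\sigma\in G_{\fp_i}$,
\[ \frac{\nu_n(\delta_i(\sigma))}{k_n-1}=\frac{\epsilon_{\cyc}(\sigma)^{k_n-1}-1}{k_n-1}\longrightarrow\log_p\epsilon_{\cyc}(\sigma). \]
By Lemma~\ref{l:limit}(1), $\nu_n(y)$ and $\nu_n(z)$ tend to $1$, while the images under $\nu_n$ of the finitely many coefficients of $\mu_{ij}$ tend to $0$. With (\ref{e:rec}) this gives
\[ \frac{\nu_n(\delta_i(\theta_{ij}))}{k_n-1}\longrightarrow\ell_i(u_j), \]
and (3) follows on taking determinants.
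\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

By Theorem~\ref{t:op}(1), we have $Df_n=\gamma_n\sE_n$ with $\gamma_n=c(1,Df_n)$. The operator $D$ does not depend on $n$, so Lemma~\ref{l:limit}(2) and Theorem~\ref{t:op}(2) give
\[ \gamma_n\longrightarrow c(1,Df_\infty)=\det(o_i(u_j))\neq0. \]
Apply $c_0$ to the equation $Df_n=\gamma_n\sE_n$. By Lemma~\ref{l:limit}(3), the result is
\[ \nu_n(D)\,c_0(f_n)=\gamma_n\,c_0(\sE_n). \]
We divide by $\gamma_n(1-k_n)^r$ and let $n\to\infty$. By (\ref{e:c0}) and Theorem~\ref{t:op}(3),
\[ \lim_{n\to\infty}\frac{L_p(\chi\omega,1-k_n)}{(1-k_n)^r}=\frac{(-1)^r\det(\ell_i(u_j))}{\det(o_i(u_j))}\,L(\chi,0)\prod_{\fp\in R'}(1-\chi(\fp)). \]
The fraction on the right is $\sR_p(\chi)$. The function $L_p(\chi\omega,s)$ is analytic at $0$, and the nonzero numbers $1-k_n$ tend to $0$. The existence of this finite limit therefore forces the Taylor coefficients of degree less than $r$ to vanish, and the limit is the coefficient of $s^r$. This proves Theorem~\ref{t:main}. \qed

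\end{document}
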